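\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newenvironment{proof}{\begin{IEEEproof}}{\end{IEEEproof}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{The Capacity of the Symmetric Primitive Relay Channel Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the relay channel in the form posed by Cover in 1987. The relay and the destination observe independent outputs of the same discrete memoryless channel, and the relay helps over a noiseless link of rate $R_0$. A series of upper bounds improving on the cut-set bound has determined the smallest $R_0$ at which full cooperation is attained, but not the capacity below that rate. We prove that this capacity is uncomputable. No algorithm, given a positive rational transition matrix and a rational $R_0$, can estimate it to within one bit, or to within any other constant. Hence there is no finite-letter capacity formula with computable cardinality bounds, and every upper bound that can be evaluated by an algorithm is loose by an arbitrarily large amount on some symmetric channel.

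The main tool is a converse inequality that bounds the rate of the relay's message by a log-determinant of the posterior covariance of the transmitted signal. Combined with measure concentration, it shows that on certain very noisy channels every good code determines a finite action of a free group. Optimizing over such actions is undecidable by a theorem of Bowen, Chapman, Lubotzky and Vidick.
\end{abstract}

\section{Introduction}\label{S:intro}

The capacity of the relay channel \cite{vdM} lies between the rates of Decode-and-Forward and Compress-and-Forward on one side and the cut-set bound on the other \cite{CEG}. Cover \cite{Cover} isolated a particularly simple case in which these do not meet. The source $X$ reaches the relay $Z$ and the destination $Y$ through two independent copies of one channel, and the relay has a noiseless link of rate $R_0$ to the destination. The relay hears no better than the destination and its transmission interferes with nothing. The only questions are what the source should send and how the relay should summarize what it hears.

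This symmetric model has been the main testing ground for converses beyond the cut-set bound. Zhang \cite{Zhang} showed that the bound is not tight for it, and Xue \cite{Xue} made the gap explicit. Wu, \"Ozg\"ur and Xie \cite{WOX} obtained stronger bounds from the geometry of typical sets. They applied them to Cover's question of the smallest link rate $R_0^*$ at which the capacity reaches its value for $R_0=\infty$. That question was then answered for Gaussian and binary symmetric channels \cite{WBO,BWO}, and for all symmetric discrete channels by Liu \cite{Liu}. Further bounds were found by Liu and \"Ozg\"ur \cite{LO} and by El Gamal, Gohari and Nair \cite{EGN}. Both ends of the capacity curve, and the point where it becomes flat, now have single-letter descriptions. It is natural to ask whether successive improvements will eventually give the whole curve.

Whether capacities must have single-letter descriptions at all was asked by K\"orner \cite{Korner}. Negative results are known for channels with memory \cite{EPG,Agarwal} and for network coding \cite{Li}. Recently Wydaeghe \cite{Wyd} constructed Gaussian networks with many relays whose capacity is uncomputable. The result closest to ours is due to Peng, who showed that the capacity of a general discrete channel with one relay cannot be approximated to within one bit. We rely on the account of it in \cite[Sec.~1]{Wyd}, where no symmetry is imposed on the channel. A theorem for general relay channels leaves Cover's model open, and there is a specific obstacle to reaching it. In the symmetric model, whether the capacity meets either of the two elementary upper bounds is decided by single-letter criteria \cite{Zhang,Liu}. An undecidable question must therefore be hidden strictly below both bounds, in the range where no matching converse has been available.

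In this paper we show that the capacity of the symmetric primitive relay channel is uncomputable. More strongly, the true strict upper bounds on it cannot be listed by any algorithm. The program of improving the cut-set bound therefore cannot end in a general formula, even for Cover's model and even if an additive error is tolerated.

The proof constructs very noisy channels on which achievability and converse agree up to and including a small term in the capacity, and the coefficient of this term is the optimum of a problem about finite permutation actions. The undecidability of that problem is the theorem of \cite{BCLV,BCV}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}, and we use it as a black box. The information-theoretic part is an inequality that charges the relay for each dimension in which the signal remains uncertain. As in \cite{WOX}, we then use concentration of measure to extract geometric structure from an arbitrary code.

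Several ingredients have precedents. The change of variables through a conditional mean uses the identity of Hatsell and Nolte \cite{HN} in the manner of Atalik, K\"ose and Gastpar \cite{AKG}. Independent posterior samples are a standard device in Bayesian inference, and are used to bound the information in a finite message in \cite{OAI}. Orthogonal projections of unbounded dimension also carry the undecidability in \cite{Wyd}, there by way of interference between many senders. Lemma~\ref{L:onesite} is a relative of the Friedgut--Kalai--Naor theorem \cite{FKN}.

\subsection{Organization of the Paper}
Section~\ref{S:model} defines the channel and Section~\ref{S:existing} collects the known results that we use. Section~\ref{S:main} states the new theorems and reduces them to a statement about subgroup tests. Section~\ref{S:channel} constructs the channels. Sections~\ref{S:ach}, \ref{S:conv} and \ref{S:rigid} prove achievability, the converse, and the passage from projections to permutations. Section~\ref{S:concl} concludes. Two auxiliary lemmas are proved in the appendices.

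\section{Channel Model}\label{S:model}

Let $W(y|x)$ be a transition matrix between finite alphabets. The \emph{symmetric primitive relay channel} with matrix $W$ has
$$p(y,z|x)=W(y|x)\,W(z|x).$$
A code of length $n$ and rate $R$ maps a uniform message with $\lceil e^{nR}\rceil$ values to an input $\bX$. The relay maps its observation $\bZ$ to an index $V$ with at most $e^{nR_0}$ values, and the destination estimates the message from $(\bY,V)$. Bold letters denote sequences of length $n$. The capacity $C_W(R_0)$ is the supremum of the rates at which the average error probability can be made to vanish. Logarithms are natural; nothing below depends on the choice of unit.

Grouping $j$ channel uses gives the symmetric channel $W^{\otimes j}$, and
\begin{equation}\label{E:product}
C_{W^{\otimes j}}(jR_0)=j\,C_W(R_0).
\end{equation}

\subsection{Computability}
An \emph{instance} is a pair $(W,R_0)$ in which $R_0$ and all entries of $W$ are positive rational numbers. A set is \emph{recursively enumerable} (r.e.) if some algorithm lists its elements. A real function $B$ of instances is \emph{upper semicomputable} if the set of triples $(W,R_0,R)$ with $R$ rational and $B(W,R_0)<R$ is r.e. Any function that can be evaluated to arbitrary precision has this property. Running time is unrestricted throughout.

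\section{Existing Results}\label{S:existing}

The first proposition consists of Compress-and-Forward over blocks of length $n$ \cite{CEG,Kim} and of Fano's inequality.

\begin{proposition}\label{P:multi}
\begin{enumerate}
\item If $\bX$ is any input and $V$ is obtained from $\bZ$ by a random map with $I(\bZ;V)<nR_0$, then $C_W(R_0)\ge \frac1n I(\bX;\bY,V)$.
\item If $R<C_W(R_0)$, then for all large $n$ there are an input $\bX$ and a function $V$ of $\bZ$ with $H(V)\le nR_0$ and $I(\bX;\bY,V)\ge nR$.
\end{enumerate}
\end{proposition}

In part 1), $V$ may have real coordinates. Fine quantization of $V$ does not increase $I(\bZ;V)$ and decreases $I(\bX;\bY,V)$ by arbitrarily little.

The second proposition is the inequality behind the blowing-up lemma.

\begin{proposition}[Marton \cite{Marton}]\label{P:marton}
Let $\nu,\nu'$ be laws on the $n$-th power of a finite set, with $\nu'$ a product law. They can be coupled so that the expected Hamming distance is at most $\sqrt{nD(\nu\|\nu')}$.
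\end{proposition}

The third concerns free groups. We let groups act on the right on $[n]=\{1,\dots,n\}$, and write $\Stab(i)=\{g:i\cdot g=i\}$.

\begin{definition}
A \emph{subgroup test} $\mathcal T$ consists of a nonempty finite set $S$, an integer $\ell\ge1$, and a function $\omega$ from the subsets of $G$ to the rationals in $[0,1]$. Here $G$ is the set of elements of length at most $\ell$ in the free group on $S$. The \emph{rejection rate} of an action of this group on $[n]$ is
$$\frac1n\sum_{i=1}^n\omega\big(\Stab(i)\cap G\big).$$
The infimum of the rejection rate over all $n$ and all actions is denoted by $\varphi(\mathcal T)$.
\end{definition}

In the terminology of \cite{BCLV}, $\omega$ is the probability of failing a random challenge and $1-\varphi(\mathcal T)$ is the sofic value.

\begin{proposition}[Bowen, Chapman, Lubotzky and Vidick {\cite[Sec.~7]{BCLV}, \cite{BCV}}]\label{P:BCLV}
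There is an algorithm that maps each Turing machine to a subgroup test $\mathcal T$, such that $\varphi(\mathcal T)=0$ if the machine halts and $\varphi(\mathcal T)>0$ if it does not.
\end{proposition}

\section{Uncomputability for Symmetric Primitive Relay Channels}\label{S:main}

\subsection{Limits to Improving on the Cut-Set Bound}

\begin{theorem}\label{T:main}
The capacity $C_W(R_0)$ of the symmetric primitive relay channel is not upper semicomputable.
\end{theorem}

The product structure turns this into a quantitative statement.

\begin{theorem}\label{T:gap}
If $B$ is upper semicomputable and $B(W,R_0)\ge C_W(R_0)$ for every instance, then
$$\sup_{(W,R_0)}\big[B(W,R_0)-C_W(R_0)\big]=\infty.$$
In particular, for no constant $\kappa$ does an algorithm estimate $C_W(R_0)$ to within $\kappa$ on every instance.
\end{theorem}

\begin{proof}
Suppose the supremum is finite. By \eqref{E:product}, $C_W(R_0)<R$ holds if and only if $B(W^{\otimes j},jR_0)<jR$ for some $j$. This is an r.e.\ condition, contrary to Theorem~\ref{T:main}. For the last assertion, let $B$ be the estimate plus a rational number larger than $\kappa$.
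\end{proof}

By a \emph{finite-letter formula} we mean a maximum of a computable continuous function over a set of probability mass functions. The alphabet sizes must be computable from the instance, and the set must be defined by finitely many non-strict inequalities between computable continuous functions. This allows minima of linear combinations of entropies, Markov conditions, and constraints on mutual informations, over any computable number of channel uses. Such a formula is upper semicomputable. Indeed, its value is below $R$ exactly when the simplex is covered by the open sets on which the objective is below $R$ or some constraint fails, and this can be verified on a sufficiently fine grid. An infimum over an enumerable family of such formulas is also upper semicomputable.

\begin{corollary}\label{C:cons}
For the symmetric primitive relay channel:
\begin{enumerate}
\item No finite-letter formula equals the capacity, or stays within a constant of it.
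\item Every computable lower bound is below the capacity by arbitrarily large amounts. This applies to Compress-and-Forward over any computable number of letters.
\item For every sound, recursively axiomatized theory able to express the statements $C_W(R_0)<R$, one of these statements is true and unprovable.
\end{enumerate}
\end{corollary}

\begin{proof}
Parts 1) and 2) follow from Theorem~\ref{T:gap} after adding a constant to the formula or bound. For part 3), the provable statements form an r.e.\ set, and by Theorem~\ref{T:main} the true ones do not.
\end{proof}

Theorem~\ref{T:gap} applies to the cut-set bound, to the bounds of \cite{WOX}, to the cardinality-bounded converses of \cite{EGN}, and to any later bound of this kind.

\subsection{Via Subgroup Tests}
Theorem~\ref{T:main} follows from the next result, which occupies the rest of the paper.

\begin{theorem}\label{T:reduction}
Given a subgroup test $\mathcal T$ and a rational $t\in(0,1)$, an algorithm can list instances $(W,R_0)$, each with a computable real number $R^*$, such that:
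\begin{enumerate}
\item if $\varphi(\mathcal T)<t$, then $C_W(R_0)\ge R^*$ for every entry of the list;
\item if $\varphi(\mathcal T)>t$, then $C_W(R_0)<R^*$ for some entry of the list.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}[Proof of Theorem~\ref{T:main}]
Suppose the true statements $C_W(R_0)<R$ could be listed. Given a Turing machine, form the test of Proposition~\ref{P:BCLV}. Search in parallel over all rational $t\in(0,1)$, all entries of the corresponding list, and all rational $R<R^*$, for a true statement $C_W(R_0)<R$. By Theorem~\ref{T:reduction}, the search succeeds exactly when $\varphi(\mathcal T)>0$. The machines that do not halt would then form an r.e.\ set, which is false.
\end{IEEEproof}

\subsection{Via Bounding the Relay's Rate by a Log-Determinant}
The converse in Theorem~\ref{T:reduction} rests on the following inequality, proved in Section~\ref{SS:logdet}. It makes no assumption on the code or on the relay's map.

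\begin{lemma}\label{L:logdet}
Let $X,B,V$ be finitely valued random variables and let $F\in\R^{D}$ be a function of $X$. Let $Z=\delta F+N$, where $0<\delta\le1$ and $N$ is standard Gaussian and independent of $(X,B)$. Suppose $V\leftrightarrow(Z,B)\leftrightarrow X$ is a Markov chain, and put $\Sigma=\operatorname{Cov}(F\mid Z,B)$. Then for every positive integer $k$,
$$H(V)+k\,I(X;Z|V,B)\ \ge\ \E\ln\det\big(I+\delta\sqrt{k}\,\Sigma\big)-\frac D2\ln\Big(1+\frac{2\,\E|F|^2}{D}\Big).$$
\end{lemma}

Put $K=k\delta^2$. For large $K$, the lemma says that a relay which loses little information must spend about $\frac12\ln K$ nats on each direction in which $F$ is uncertain. The source therefore gains by confining its signal to a subspace.

Our channel exploits this through three parallel components. The first forces a designated letter of each input to behave like an i.i.d.\ sequence. The second is a weak Gaussian channel, on which the relay pays for dimensions. The third pays the source a reward that depends on its input. We set the reward so that it covers the price of the dimensions only if the Gaussian signal is an orthogonal projection of a vector built from the designated letters. Because the input alphabet is finite, this projection must come from permutations of the time indices. A smaller part of the reward then measures their rejection rate.

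\section{The Channel Associated with a Subgroup Test}\label{S:channel}

Fix $\mathcal T$ and $t$, and let $e\in G$ be the identity.

\subsection{Cells and Frames}
A \emph{cell} is a set $c\subset G$ of size two or three such that $e\in c$ and $w^{-1}w'\in G$ for all $w,w'\in c$. Let $m$ be the number of cells, and let
$$\mathcal A=\{(c,w): c\text{ is a cell},\ w\in c\},\qquad d=|\mathcal A|.$$
Let $q$ be the least power of two with $q\ge\max\{|G|,d+2\}$.

A \emph{frame} is a map $\theta:[q]\to\R^{\mathcal A}$ whose coordinates $\theta_a$ have mean zero and are orthonormal under the uniform law on $[q]$. Put $L=\max_u|\theta(u)|$, so that $m\le d\le L^2$. For $\bu\in[q]^n$ let
$$r=r(\bu)=(\theta(u_1),\dots,\theta(u_n))\in\R^{nd},$$
with coordinates indexed by $[n]\times\mathcal A$. For any vector $y\in\R^{nd}$, $y_i\in\R^d$ denotes its $i$-th block. Always $|r|\le L\sqrt n$. If $\bu$ is uniform, then $\E r=0$ and $\E rr^{\mathsf T}=I$.

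A frame is \emph{generic} if the following hold for every $a\in\mathcal A$.
\begin{enumerate}
\item[(G1)] $\theta_a(u_1)+\theta_a(u_2)=\theta_a(u_3)+\theta_a(u_4)$ only if $\{u_1,u_2\}=\{u_3,u_4\}$ as multisets. In particular, $\theta_a$ is injective.
\item[(G2)] If $\pi:[q]\to[q]$ is not the identity, then $\theta_a\circ\pi$ is not a linear combination of the coordinates of $\theta$.
\end{enumerate}

\begin{lemma}\label{L:generic}
There is a generic frame with rational values.
\end{lemma}
\begin{proof}
See Appendix~\ref{A:generic}.
\end{proof}

For $x=(x_g)_{g\in G}\in[q]^G$, define $f(x)\in\R^{\mathcal A}$ and $\rho(x)\in\R$ by
\begin{align}
f_{(c,w)}(x)&=\frac1{|c|}\sum_{w'\in c}\theta_{(c,w')}(x_{w^{-1}w'}),\label{E:f}\\
\rho(x)&=|\theta(x_e)|^2-|f(x)-\theta(x_e)|^2=2\langle f(x),\theta(x_e)\rangle-|f(x)|^2.\label{E:rho}
\end{align}
Then $|f|^2\le dL^2$ and $-3dL^2\le\rho\le L^2$.

\subsection{The Cost Function}
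We need a rational function $\cost$ on $[q]^G$ such that, for every action on $[n]$, every $i$, and uniform $\bu\in[q]^n$,
\begin{equation}\label{E:cost}
\E\cost\big((u_{i\cdot g})_{g\in G}\big)=\omega\big(\Stab(i)\cap G\big).
\end{equation}
Let $\cost(x)$ depend only on the partition of $G$ into the level sets of $x$. If $g\mapsto i\cdot g$ has level-set partition $\lambda$, then $g\mapsto u_{i\cdot g}$ has a given coarsening $\lambda'$ of $\lambda$ as its partition with probability
$$q(q-1)\cdots(q-|\lambda'|+1)\big/q^{|\lambda|}.$$
These probabilities form a triangular matrix, and its diagonal is positive because $q\ge|G|$. The set $\Stab(i)\cap G$ is the block of $\lambda$ that contains $e$. Inverting the matrix therefore gives a computable rational solution of \eqref{E:cost}.

\subsection{The Channel}
The list in Theorem~\ref{T:reduction} has one entry for each choice of:
\begin{itemize}
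\item a frame $\theta$ with rational values;
\item a rational $\beta\in(0,1]$ with $\beta\max_x|\cost(x)|\le1$;
\item integers $K\ge3$ and $J\ge4AK$, where $A=4dL^2+1$.
\end{itemize}
Set
$$\epsilon=\frac1K,\qquad \delta=\frac1J,\qquad \eta=\frac{\ln K}{2K},$$
and
\begin{equation}\label{E:a}
a(x)=A-|f(x)|^2+\eta\big[\rho(x)-\beta\cost(x)\big]\in[0,2A].
\end{equation}
Compute rational numbers $\alpha(x)\in[0,\frac12]$ with $|\alpha(x)^2-\delta^2a(x)|\le\delta^4$.

The input is a pair $(x,b)\in[q]^G\times\{\pm1\}$. We regard $f$, $\rho$, $\cost$, $a$ and $\alpha$ as functions of the input that ignore $b$. The output $Y=(Y_0,Y_1,Y_2)$ has three components, independent given the input:
\begin{itemize}
\item $Y_0\in[q]$ has law $T_\epsilon(y|x_e)$, where $T_\epsilon(y|u)=\epsilon\mathbf 1\{y=u\}+(1-\epsilon)/q$;
\item $Y_1=\delta f(x)+N$, where $N$ is standard Gaussian in $\R^d$;
\item $Y_2\in\{\pm1\}$ has mean $b\,\alpha(x)$.
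\end{itemize}
The relay's observation $Z=(Z_0,Z_1,Z_2)$ is a conditionally independent copy of $Y$. To obtain a finite rational channel we quantize the Gaussian component.

\begin{lemma}\label{L:quant}
Given distinct rational points $\mu_1,\dots,\mu_l\in\R^d$ and a rational $\vartheta>0$, one can compute a finite set $\Omega\subset\R^d$ of rational points and a positive rational transition matrix $W'$ from $[l]$ to $\Omega$ with the following property. There is one random map $Y_1\mapsto\hat Y_1$ such that, for each $j$, if $Y_1\sim\mathcal N(\mu_j,I)$ then $\hat Y_1\sim W'(\cdot|j)$ and $\E|\hat Y_1-Y_1|^2\le\vartheta^2$.
\end{lemma}
\begin{proof}
See Appendix~\ref{A:quant}.
\end{proof}

Apply the lemma to the distinct values of $\delta f$, with $\vartheta=\delta^3$. Let $W$ be the channel from $(x,b)$ to $\hat Y=(Y_0,\hat Y_1,Y_2)$. Its entries are positive and rational.

Let $Q$ be the joint law of $(Y_0,Z_0)$ when $x_e$ is uniform, and let $C_0=I(x_e;Y_0,Z_0)$ under that law. Choose a rational $R_0$, and define $R^*$, by
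\begin{align}
0&<R_0-\ln(2q)-\frac m2\ln(1+6K)<1,\label{E:R0}\\
R^*&=C_0+\delta^2\Big[A+\eta(m-\beta t)-\frac{2A}{K}\Big].\label{E:Rstar}
\end{align}

\subsection{Proof of Theorem~\ref{T:reduction}}
For $y,y'\in\R^d$ put
$$\Phi(y,y')=\min_{x\in[q]^G}\Big\{|y-\theta(x_e)|^2+|y'-f(x)|^2+\beta\cost(x)\Big\}.$$
Define
\begin{equation}\label{E:Lambda}
\Lambda(\theta,\beta)=\inf_{n,P}\ \frac1n\sum_{i=1}^n\E\,\Phi\big(r_i,(Pr)_i\big),
\end{equation}
where $\bu$ is uniform on $[q]^n$ and $P$ ranges over the orthogonal projections of $\R^{nd}$. Taking $P=0$ shows that $\Lambda\le dL^2+1$.

\begin{proposition}\label{P:ach}
If $\varphi(\mathcal T)<t$, then $C_W(R_0)\ge R^*$ for all $\theta,\beta,K,J$.
\end{proposition}

\begin{proposition}\label{P:conv}
If $\Lambda(\theta,\beta)>\beta t$, then for every sufficiently large $K$, $C_W(R_0)<R^*$ for all sufficiently large $J$.
\end{proposition}

\begin{proposition}\label{P:rigid}
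If $\theta$ is generic and $\varphi(\mathcal T)>t$, then $\Lambda(\theta,\beta)>\beta t$ for all sufficiently small $\beta>0$.
\end{proposition}

Part 1) of Theorem~\ref{T:reduction} is Proposition~\ref{P:ach}. For part 2), choose $\theta$ by Lemma~\ref{L:generic}, then $\beta$ by Proposition~\ref{P:rigid}, and then $K$ and $J$ by Proposition~\ref{P:conv}. These choices need not be effective, since the list contains all of them. It remains to prove the three propositions.

\section{Proof of Proposition~\ref{P:ach}}\label{S:ach}

Take an action on $[n]$ with rejection rate below $t$. Let $\bu\in[q]^n$ and $\mathbf b\in\{\pm1\}^n$ be uniform and independent, and use the input
$$X_i=\big((u_{i\cdot g})_{g\in G},\,b_i\big),\qquad i\in[n].$$
The sets $\{(j\cdot w,(c,w)):w\in c\}$, for $j\in[n]$ and $c$ a cell, partition $[n]\times\mathcal A$ into $mn$ classes. Let $P$ be the orthogonal projection that averages over each class; it has rank $mn$. The class containing $(i,(c,w))$ is the one with $j=i\cdot w^{-1}$. By \eqref{E:f}, the vector $F=(f(X_1),\dots,f(X_n))$ therefore equals $Pr$. Using \eqref{E:rho} and \eqref{E:cost},
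\begin{equation}\label{E:moments}
\E|F|^2=mn,\qquad \sum_i\E\rho(X_i)=mn,\qquad\sum_i\E\cost(X_i)\le tn.
\end{equation}

The relay uses $V=(\bZ_0,\bZ_2,\hat V_1)$, where
$$\hat V_1=P\hat\bZ_1+N'/\sqrt K$$
and $N'$ is an independent standard Gaussian vector in the range of $P$.

\subsection{The Link Rate}
Before quantization, $\E|P\bZ_1|^2=(1+\delta^2)mn\le2mn$. The quantization error has second moment at most $n\delta^6\le mn$. Hence $\E|P\hat\bZ_1|^2\le(\sqrt2+1)^2mn\le 6mn$. The Gaussian entropy bound in dimension $mn$ gives
$$I(\hat\bZ;V)\le n\ln(2q)+\frac{mn}2\ln(1+6K)<nR_0 .$$

\subsection{The Information Rate}
Put $\kappa=K/(K+1)$ and $s=(1+\kappa)\delta^2$. The destination can form
$$\hat U=\frac{P\hat\bY_1+\kappa\hat V_1}{\sqrt{1+\kappa}}.$$
Let $U$ be the same expression computed from the unquantized $\bY_1$ and $\bZ_1$. Then $U$ is $\sqrt s\,F$ plus standard Gaussian noise in the range of $P$, and $\E|\hat U-U|\le2\delta^3\sqrt n$. Writing $O=(\bY_0,\bZ_0)$, the chain rule gives
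\begin{equation}\label{E:three}
I(\bX;\hat\bY,V)\ge nC_0+I(\bu;\hat U|O)+I(\mathbf b;\bY_2,\bZ_2|\bu).
\end{equation}

We first bound the middle term. Let $\mathcal N$ denote a standard Gaussian law of the appropriate dimension. Then
$$I(\bu;U|O)=\frac s2\,\E|F|^2-\E D(P_{U|O}\|\mathcal N).$$
Given $O$, the vector $U$ is distributed as the image under $P$ of $\sqrt s\,r+N$, whose $n$ blocks are independent. By data processing, the divergence is at most the sum of the divergences of the blocks. We bound each of these by the $\chi^2$-divergence. With $u,u'$ independent draws from the law of $u_i$ given $O_i$, it equals
$$\E\, e^{s\langle\theta(u),\theta(u')\rangle}-1\le s\,\big|\E[\theta(u_i)|O_i]\big|^2+s^2L^4,$$
where we used $sL^2\le1$. The channel $T_\epsilon$ copies its input with probability $\epsilon$ and otherwise outputs an independent uniform letter. If neither $Y_{0i}$ nor $Z_{0i}$ is a copy, they say nothing about $u_i$. So Jensen's inequality gives $\E|\E[\theta(u_i)|O_i]|^2\le2\epsilon L^2$, and
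$$I(\bu;U|O)\ge n\Big(\frac{sm}2-2\epsilon sL^2-s^2L^4\Big).$$

To pass to $\hat U$, consider the information density of the unquantized pair,
$$\imath(\bu;y|O)=\ln\frac{p_{U|\bu}(y|\bu)}{p_{U|O}(y|O)}.$$
Its gradient in $y$ is $\sqrt s\,(F-\E[F|U=y,O])$, of norm at most $2L\sqrt{sn}$. The variational lower bound on mutual information gives
$$I(\bu;\hat U|O)\ge\E\,\imath(\bu;\hat U|O)\ge I(\bu;U|O)-4L\sqrt s\,\delta^3n.$$
Since $2\delta^2-\delta^2/K\le s\le2\delta^2$, we conclude that
\begin{equation}\label{E:mid}
\frac1nI(\bu;\hat U|O)\ge\delta^2m-\frac{\delta^2}{K}\Big(\frac m2+4L^2\Big)-\delta^4(4L^4+6L).
\end{equation}

For the last term of \eqref{E:three}, a sign with mean $\alpha$ has divergence at least $\alpha^2/2$ from a uniform sign. Given $\bu$, the pair $(Y_{2i},Z_{2i})$ has law $(1+\alpha^2yz)/4$, whose divergence from uniform is at most $\alpha^4$. By \eqref{E:a} and \eqref{E:moments},
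\begin{align}
\frac1nI(\mathbf b;\bY_2,\bZ_2|\bu)&\ge\frac1n\sum_i\E\big[\alpha(X_i)^2-\alpha(X_i)^4\big]\nonumber\\
&\ge\delta^2\big[A-m+\eta(m-\beta t)\big]-\delta^4(1+9A^2).\label{E:last}
\end{align}
The $\delta^4$ terms in \eqref{E:mid} and \eqref{E:last} total at most $16A^2\delta^4\le\delta^2/K$. Also $m/2+4L^2+1\le2A$. Thus \eqref{E:three} is at least $nR^*$, and Proposition~\ref{P:multi} completes the proof.

\section{Proof of Proposition~\ref{P:conv}}\label{S:conv}

In this section the constants in $O(\cdot)$ depend only on $\mathcal T,\theta,\beta$. Besides Lemma~\ref{L:logdet} we need the following lemma, proved in Section~\ref{SS:transfer}. It says that if a noisy copy of $\bu$ is close to a product sequence, then $\bu$ itself looks uniform to every projection. For an orthogonal projection $P$ of $\R^{nd}$, write
$$\xi_P=(r_i,(Pr)_i)\in\R^{2d},$$
with $i$ uniform on $[n]$ and independent of $\bu$.

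\begin{lemma}\label{L:transfer}
Let $\Psi:\R^{2d}\to[0,\infty)$ be continuous and of at most quadratic growth, and let $\gamma>0$. There is $\epsilon_0>0$, and for each $\epsilon\in(0,\epsilon_0]$ there is $\tau_0>0$, such that the following holds for all $n$ and $P$. Let $\mu$ be a law on $[q]^n$, and let $\mu'$ be a product law whose marginals are within total variation $\epsilon$ of uniform. Suppose the outputs of $T_\epsilon^{\otimes n}$ with inputs $\mu$ and $\mu'$ can be coupled with expected Hamming distance at most $\tau_0n$. Then
$$\E_\mu\Psi(\xi_P)\ge\E_{\rm unif}\Psi(\xi_P)-\gamma .$$
\end{lemma}

Write $\Lambda=\Lambda(\theta,\beta)$, and suppose $C_W(R_0)\ge R^*$. By Proposition~\ref{P:multi}, for all large $n$ there are $\bX$ and $V$ with
\begin{equation}\label{E:code}
H(V)\le nR_0,\qquad I(\bX;\bY,V)\ge n(R^*-\delta^4).
\end{equation}
Here we have returned to the unquantized outputs. This can only increase the mutual information, and $V$ is now a random function of $\bZ$. Let $u_i$ be the letter $x_e$ of $X_i$, and put
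$$F=(f(X_i))_{i\le n},\qquad B=(\bZ_0,\bZ_2),\qquad \Gamma=\sum_{i=1}^n\big[\rho(X_i)-\beta\cost(X_i)\big].$$
Note that $\Gamma\le n(L^2+1)$.

\subsection{An Upper Bound on the Posterior Dimension}
All output components are conditionally independent given $\bX$, and $V\leftrightarrow(\bX,B)\leftrightarrow\bY$ is a Markov chain. Hence
\begin{align}
I(\bX;\bY,V)\le{}& I(\bX;\bY_0,\bZ_0)+I(\bX;\bY_1)+I(\bX;\bY_2)+I(\bX;\bZ_2)\nonumber\\
&+I(\bX;V|B).\label{E:split}
\end{align}
We treat these terms in turn.

By symmetry, the divergence of $T_\epsilon(\cdot|u)\otimes T_\epsilon(\cdot|u)$ from $Q$ equals $C_0$ for every $u$. So the first term is $nC_0-D_0$, where $D_0=D(P_{\bY_0\bZ_0}\|Q^{\otimes n})$.

Comparison with a standard Gaussian gives $I(\bX;\bY_1)\le\frac{\delta^2}2\E|F|^2$. Comparison with uniform signs bounds each of the next two terms by $\sum_i\E[\alpha(X_i)^2/2+\alpha(X_i)^4]$.

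Finally, with $I_V=I(\bX;\bZ_1|V,B)$,
$$I(\bX;V|B)=I(\bX;\bZ_1|B)-I_V\le\frac{\delta^2}2\E|F|^2-I_V .$$
When we add these bounds, the term $-|f|^2$ in \eqref{E:a} cancels the Gaussian terms:
$$I(\bX;\bY,V)\le nC_0+\delta^2(nA+\eta\,\E\Gamma)-D_0-I_V+O(n\delta^4).$$
Comparing with \eqref{E:code} and \eqref{E:Rstar}, and using $\delta^2\le1/K$, we get
\begin{equation}\label{E:budget}
D_0+I_V\le\delta^2\eta\,\big[\E\Gamma-n(m-\beta t)\big]+O(n\delta^2/K).
\end{equation}

Apply Lemma~\ref{L:logdet} with the integer $k=K/\delta^2$ and $\Sigma=\operatorname{Cov}(F|\bZ)$. We have $k\delta^2\eta=\frac12\ln K$, and $R_0\le\frac m2\ln K+O(1)$ by \eqref{E:R0}. Therefore
\begin{equation}\label{E:logdet}
\E\ln\det(I+\sqrt K\,\Sigma)\le\frac{\ln K}2\,\big[\E\Gamma+n\beta t\big]+O(n).
\end{equation}
Let $\Pi=\Pi(\bZ)$ be the orthogonal projection onto the span of $\E[F|\bZ]$ and the eigenvectors of $\Sigma$ with eigenvalue at least $1/\ln K$. There are at most $nd$ such eigenvalues, and each contributes at least $\frac12\ln K-\ln\ln K$ to the log-determinant. So \eqref{E:logdet} gives
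\begin{equation}\label{E:upper}
\E\big[\rank\Pi-\Gamma\big]\le n\beta t+O\Big(n\,\frac{1+\ln\ln K}{\ln K}\Big)+1.
\end{equation}
The definition of $\Pi$ also gives
\begin{equation}\label{E:resid}
\E\big[|(I-\Pi)F|^2\,\big|\,\bZ\big]\le\frac{nd}{\ln K}.
\end{equation}

\subsection{A Lower Bound on the Posterior Dimension}
Let $\mu_{\bZ}$ be the posterior law of $\bu$ given $\bZ$, and let $\mu'_{\bZ}=\bigotimes_iT_\epsilon(\cdot|Z_{0i})$. The marginals of $\mu'_{\bZ}$ are within $\epsilon$ of uniform. Passing these two laws through $T_\epsilon^{\otimes n}$ gives, respectively, $P_{\bY_0|\bZ}$ and the product law $Q^{\otimes n}(\cdot|\bZ_0)$. Define $\tau\ge0$ by
$$n\tau^2=D\big(P_{\bY_0|\bZ}\,\big\|\,Q^{\otimes n}(\cdot|\bZ_0)\big).$$
By Proposition~\ref{P:marton}, the two output laws can be coupled with expected Hamming distance at most $\tau n$. Since \eqref{E:budget} implies $D_0=O(n\delta^2)$,
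\begin{align}
n\,\E\tau^2&\le D_0+I(\bY_0;\bZ_1,\bZ_2|\bZ_0)\nonumber\\
&\le D_0+I(\bX;\bZ_1)+I(\bX;\bZ_2)=O(n\delta^2).\label{E:tau}
\end{align}

Set $\gamma=(\Lambda-\beta t)/2$ and
$$\Psi(y,y')=\Phi(y,y')+1+|y-y'|^2+\max\{L^2-|y|^2,0\}.$$
This function is nonnegative, continuous and of at most quadratic growth. Take $K$ large enough that $\epsilon=1/K\le\epsilon_0$ in Lemma~\ref{L:transfer}, and let $\tau_0$ be the corresponding constant.

For uniform $\bu$ and any projection $P$, we have $\E|r|^2=nd$ and $\E|r-Pr|^2=nd-\rank P$. By \eqref{E:Lambda},
\begin{equation}\label{E:unif}
n\,\E_{\rm unif}\Psi(\xi_P)\ge n(\Lambda+1+L^2)-\rank P .
\end{equation}
On the other hand, splitting vectors along $\Pi$ and $I-\Pi$ gives the identity
$$|F-r|^2=|F-\Pi r|^2+|r-\Pi r|^2-2\langle(I-\Pi)F,r\rangle .$$
Use it in \eqref{E:rho}, and take $x$ to be the actual input in the minimum that defines $\Phi$. This yields
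\begin{align*}
-\Gamma&=|F-r|^2-|r|^2+\beta\sum_i\cost(X_i)\\
&\ge\sum_i\big[\Psi(r_i,(\Pi r)_i)-1-L^2\big]-2\langle(I-\Pi)F,r\rangle .
\end{align*}
Now condition on $\bZ$, which fixes $\Pi$. If $\tau\le\tau_0$, then Lemma~\ref{L:transfer}, \eqref{E:unif} and \eqref{E:resid} give
$$\rank\Pi-\E[\Gamma|\bZ]\ge n\Big(\Lambda-\gamma-2L\sqrt{d/\ln K}\Big).$$
Otherwise the left side is still at least $-n(L^2+1)$. By \eqref{E:tau}, the second case has probability $O(\delta^2/\tau_0^2)$.

Average over $\bZ$, compare with \eqref{E:upper}, and let $n\to\infty$. Since $\Lambda-\gamma-\beta t=\gamma$, we obtain
$$\gamma\le2L\sqrt{\frac d{\ln K}}+O\Big(\frac{1+\ln\ln K}{\ln K}\Big)+O\Big(\frac{\delta^2}{\tau_0^2}\Big).$$
For large $K$, the first two terms total less than $\gamma/2$. For such a $K$, $\tau_0$ is fixed, and the third term is less than $\gamma/2$ once $J=1/\delta$ is large. This contradiction proves Proposition~\ref{P:conv}.

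\subsection{Proof of Lemma~\ref{L:logdet}}\label{SS:logdet}
Given $(Z,B,V)$, draw $X^1,\dots,X^k$ independently from the posterior law of $X$ given $(Z,B)$, and write $\bar X=(X^1,\dots,X^k)$. Each $(X^j,Z,B,V)$ has the law of $(X,Z,B,V)$. Conditional independence of the samples gives
$$I(Z;\bar X|V,B)=H(\bar X|V,B)-kH(X|Z,B)\le k\,I(X;Z|V,B).$$
Consequently
\begin{equation}\label{E:replica}
I(Z;\bar X|B)\le I(V;\bar X|B)+I(Z;\bar X|V,B)\le H(V)+k\,I(X;Z|V,B).
\end{equation}

We now bound the left side from below. Let $\bar F_b(z)=\E[F|Z=z,B=b]$. Given $B=b$, the posterior is proportional to the prior times $\exp(\delta\langle F,z\rangle-\delta^2|F|^2/2)$. Differentiating shows that $\bar F_b$ has Jacobian $\delta\Sigma$. The map
$$z\mapsto z+\sqrt k\,\bar F_b(z)$$
thus has Jacobian $I+\delta\sqrt k\,\Sigma\succeq I$, and in particular it is injective. Put $Z'=Z+\sqrt k\,\bar F_B(Z)$. By change of variables,
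\begin{align}
h(Z'|B)&=h(Z|B)+\E\ln\det(I+\delta\sqrt k\,\Sigma)\nonumber\\
&\ge\frac D2\ln(2\pi e)+\E\ln\det(I+\delta\sqrt k\,\Sigma).\label{E:jac}
\end{align}
Let $\hat F$ be the average of $F$ over the $k$ samples. Given $(Z,B)$, it has mean $\bar F_B(Z)$ and covariance $\Sigma/k$. Hence
$$\E|Z'-\sqrt k\,\hat F|^2=\E|Z|^2+\E\tr\Sigma\le D+2\,\E|F|^2,$$
and the Gaussian entropy bound gives
\begin{equation}\label{E:maxent}
h(Z'|\bar X,B)\le h(Z'-\sqrt k\,\hat F)\le\frac D2\ln\Big[2\pi e\Big(1+\frac{2\,\E|F|^2}D\Big)\Big].
\end{equation}
By injectivity, $I(Z;\bar X|B)=h(Z'|B)-h(Z'|\bar X,B)$. Combining \eqref{E:replica}--\eqref{E:maxent} proves the lemma.

\subsection{Proof of Lemma~\ref{L:transfer}}\label{SS:transfer}
We first compare characteristic functions. Let $M$ be a real $n\times nd$ matrix with operator norm at most $T$, and split it into $1\times d$ blocks $M_{ij}$. Then
$$\sum_j|M_{ij}|^2\le T^2,\qquad\sum_i|M_{ij}|^2\le dT^2 .$$
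If $\mathbf y,\mathbf y'\in[q]^n$ differ exactly on a set $\Delta$ of positions, the Cauchy--Schwarz inequality gives
\begin{equation}\label{E:lip}
\frac1n\sum_i\big|\big(M(r(\mathbf y)-r(\mathbf y'))\big)_i\big|\le2LT\sqrt{|\Delta|/n}.
\end{equation}

Put $g_{ij}(y)=M_{ij}\theta(y)$. This function has mean zero under the uniform law and is bounded by $L|M_{ij}|$. Define
$$h_{ij}(y)=\frac1\epsilon\Big[e^{\ii g_{ij}(y)}-\frac{1-\epsilon}q\sum_{y'}e^{\ii g_{ij}(y')}\Big],\qquad H_i(\mathbf y)=\prod_jh_{ij}(y_j).$$
These functions invert the channel, in the sense that $\sum_yT_\epsilon(y|u)h_{ij}(y)=e^{\ii g_{ij}(u)}$. So if $\mathbf y$ is the output of $T_\epsilon^{\otimes n}$ with input $\bu$,
\begin{equation}\label{E:invert}
\E[H_i(\mathbf y)\mid\bu]=e^{\ii(Mr(\bu))_i}.
\end{equation}
From $|e^{\ii v}-1-\ii v|\le v^2/2$ we get $|h_{ij}-1-\ii g_{ij}/\epsilon|\le L^2|M_{ij}|^2/\epsilon$. Applying the same inequality to $e^{\ii g_{ij}/\epsilon}$, we can write
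$$h_{ij}=e^{\ii g_{ij}/\epsilon}(1+\zeta_{ij}),\qquad|\zeta_{ij}|\le\lambda|M_{ij}|^2,\qquad\lambda=2L^2/\epsilon^2 .$$
Thus
$$H_i(\mathbf y)=e^{\ii(Mr(\mathbf y))_i/\epsilon}\prod_j\big(1+\zeta_{ij}(y_j)\big).$$
Changing the factors in $\Delta$ one at a time gives
$$|H_i(\mathbf y)-H_i(\mathbf y')|\le e^{\lambda T^2}\Big[\frac1\epsilon\big|\big(M(r(\mathbf y)-r(\mathbf y'))\big)_i\big|+2\lambda\sum_{j\in\Delta}|M_{ij}|^2\Big].$$
Average this over $i$ and over the assumed coupling. By \eqref{E:lip} and \eqref{E:invert}, it bounds the difference between the characteristic functions under $\mu$ and under $\mu'$.

The law $\mu'$ can be coupled to the uniform law with expected Hamming distance at most $\epsilon n$, and \eqref{E:lip} applies directly to that coupling. Altogether,
\begin{align}
&\frac1n\sum_i\Big|\E_\mu e^{\ii(Mr)_i}-\E_{\rm unif}\,e^{\ii(Mr)_i}\Big|\nonumber\\
&\qquad\le2LT\sqrt\epsilon+e^{\lambda T^2}\Big[\frac{2LT\sqrt{\tau_0}}\epsilon+2\lambda dT^2\tau_0\Big].\label{E:char}
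\end{align}
For $v\in\R^{2d}$, the numbers $\langle v,(r_i,(Pr)_i)\rangle$ have the form $(Mr)_i$ with $\|M\|\le2|v|$. So \eqref{E:char} bounds the difference between the characteristic functions of $\xi_P$ under $\mu$ and under the uniform law, for all $|v|\le T/2$.

Under the uniform law and given $i$, each coordinate of $\xi_P$ is a sum of independent centered terms whose squared suprema total at most $L^2$. Hence $\E_{\rm unif}|\xi_P|^4$ is bounded uniformly in $n$ and $P$. There is therefore a continuous compactly supported function $\Psi_0$, with $0\le\Psi_0\le\Psi$, such that $\E_{\rm unif}(\Psi-\Psi_0)(\xi_P)\le\gamma/4$ for all $n$ and $P$. Smoothing $\Psi_0$ and truncating its Fourier integral, we approximate it uniformly to within $\gamma/8$ by
$$\Psi_1(\xi)=\int_{|v|\le T/2}\psi(v)\,e^{\ii\langle v,\xi\rangle}\,dv$$
for some $T$ and some integrable $\psi$. Choose $\epsilon_0$, and then $\tau_0$, so that $\|\psi\|_1$ times the right side of \eqref{E:char} is at most $\gamma/2$. Then
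$$\E_\mu\Psi\ge\E_\mu\Psi_0\ge\E_{\rm unif}\Psi_0-\tfrac34\gamma\ge\E_{\rm unif}\Psi-\gamma ,$$
as claimed.

\section{Proof of Proposition~\ref{P:rigid}}\label{S:rigid}

In this section $\bu$ is uniform and $\theta$ is generic. The following lemma is proved in Section~\ref{SS:onesite}.

\begin{lemma}\label{L:onesite}
For every $a\in\mathcal A$ and $\gamma>0$ there is $\gamma'>0$ with the following property, for all $n$. If $\Xi=\sum_{j=1}^n\langle v_j,\theta(u_j)\rangle$ with $\sum_j|v_j|^2=1$, and
$$\E\operatorname{dist}\big(\Xi,\theta_a([q])\big)^2\le\gamma',$$
then $\E(\Xi-\theta_a(u_j))^2\le\gamma$ for some $j$.
\end{lemma}

Suppose that $\Lambda(\theta,\beta)\le\beta t$ along a sequence $\beta\to0$. We will construct actions with rejection rate at most $t+o(1)$, which contradicts $\varphi(\mathcal T)>t$. Here $o(1)$ refers to this sequence and is uniform in $n$ and in the indices. ``Almost all'' means all but an $o(1)$ fraction of $[n]$.

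For each $\beta$ choose $n$ and $P$ for which the average in \eqref{E:Lambda} is at most $\beta t+\beta^2$. Let $x^i=x^i(\bu)$ attain the minimum in $\Phi(r_i,(Pr)_i)$, and put
$$\Delta_i=\E\big[|r_i-\theta(x^i_e)|^2+|(Pr)_i-f(x^i)|^2\big].$$
The function $\cost$ is bounded and does not depend on $\beta$. Hence
\begin{equation}\label{E:avg}
\frac1n\sum_i\Delta_i=O(\beta),\qquad\frac1n\sum_i\E\cost(x^i)\le t+\beta .
\end{equation}
Call $i$ \emph{good} if $\Delta_i\le\sqrt\beta$. Almost all $i$ are good.

\subsection{From the Projection to Maps of the Time Indices}
Let $i$ be good. Since $\theta$ is injective, $x^i_e=u_i$ with probability $1-o(1)$; put $\sigma_e(i)=i$. For $g\in G\setminus\{e\}$, consider the cell $c=\{e,g\}$. By \eqref{E:f},
$$2f_{(c,e)}(x)-\theta_{(c,e)}(x_e)=\theta_{(c,g)}(x_g).$$
So the coordinate $(i,(c,e))$ of $(2P-I)r$ is within $o(1)$ of $\theta_{(c,g)}(x^i_g)$ in mean square. The matrix $2P-I$ is orthogonal, so its rows are unit vectors and Lemma~\ref{L:onesite} applies. It provides an index $\sigma_g(i)$ such that $\theta_{(c,g)}(x^i_g)-\theta_{(c,g)}(u_{\sigma_g(i)})$ is $o(1)$ in mean square. By the injectivity in (G1),
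\begin{equation}\label{E:letters}
\Pr\big(x^i_g=u_{\sigma_g(i)}\text{ for all }g\in G\big)=1-o(1).
\end{equation}

Substitute \eqref{E:letters} into \eqref{E:f}, and recall that the coordinates of $r$ are orthonormal. It follows that, for good $i$ and every $(c,w)\in\mathcal A$, row $(i,(c,w))$ of $P$ is within Euclidean distance $o(1)$ of
\begin{equation}\label{E:rows}
\frac1{|c|}\sum_{w'\in c}\mathbf e_{(\sigma_{w^{-1}w'}(i),\,(c,w'))},
\end{equation}
where $\mathbf e$ denotes a standard basis vector.

We draw two conclusions for small $\beta$. First, with $c=\{e,g\}$, row $(i,(c,e))$ has an entry of at least $1/3$ in column $(\sigma_g(i),(c,g))$. Columns of $P$ have norm at most one, so $\sigma_g$ is at most nine-to-one on the good indices. Call $i$ \emph{regular} if $i$ and all $\sigma_g(i)$ are good. Then almost all $i$ are regular.

Second, let $i$ be regular, let $c$ be a cell, let $g\in c$, and put $j=\sigma_g(i)$. Since $PP^{\mathsf T}=P$, the inner product of rows $(i,(c,e))$ and $(j,(c,g))$ equals the corresponding entry of $P$. By \eqref{E:rows}, this entry is $1/|c|+o(1)$. Again by \eqref{E:rows}, the inner product is
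$$\frac1{|c|^2}\,\#\big\{w'\in c:\sigma_{w'}(i)=\sigma_{g^{-1}w'}(j)\big\}+o(1).$$
So every $w'\in c$ is counted:
\begin{equation}\label{E:cocycle}
\sigma_{w'}(i)=\sigma_{g^{-1}w'}(\sigma_g(i))\qquad\text{for all regular }i\text{ and all }g,w'\in c .
\end{equation}

\subsection{From the Maps to an Action}
Taking $c=\{e,g\}$ and $w'=e$ in \eqref{E:cocycle} gives $\sigma_{g^{-1}}(\sigma_g(i))=i$ for regular $i$. For each $s\in S$, the map $\sigma_s$ is therefore injective on the regular indices. Extend this restriction to a permutation of $[n]$. These permutations define an action of the free group, and we claim that for each $g\in G$,
\begin{equation}\label{E:action}
i\cdot g=\sigma_g(i)\qquad\text{for almost all }i .
\end{equation}

This is clear for $g=e$ and for $g\in S$. Let $s\in S$. For almost all $i$, both $i$ and $j=\sigma_{s^{-1}}(i)$ are regular, because $\sigma_{s^{-1}}$ is at most nine-to-one. Then $j\cdot s=\sigma_s(j)=i$, which proves \eqref{E:action} for $s^{-1}$.

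Now let $gs\in G$ be a reduced word of length at least two, with $s\in S\cup S^{-1}$, and assume \eqref{E:action} for $g$. The set $\{e,g,gs\}$ is a cell, so \eqref{E:cocycle} gives $\sigma_{gs}(i)=\sigma_s(\sigma_g(i))$ for regular $i$. Since $i\mapsto i\cdot g$ is a bijection, for almost all $i$ we have
$$i\cdot gs=\sigma_s(i\cdot g)=\sigma_s(\sigma_g(i))=\sigma_{gs}(i).$$
Induction on the length proves \eqref{E:action}.

By \eqref{E:letters} and \eqref{E:action}, for almost all $i$ we have $x^i=(u_{i\cdot g})_{g\in G}$ with probability $1-o(1)$. By \eqref{E:cost} and \eqref{E:avg}, the action has rejection rate at most $t+o(1)$. This proves Proposition~\ref{P:rigid}.

\subsection{Proof of Lemma~\ref{L:onesite}}\label{SS:onesite}
If the lemma fails, there is a sequence of sums $\Xi$ whose mean square distance from $\theta_a([q])$ tends to zero, and for which the conclusion fails with a fixed $\gamma$. Every partial sum of $\Xi$ has fourth moment at most $3+L^4$.

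Suppose first that $\max_j|v_j|^2\le1-\kappa$ along a subsequence, for some $\kappa\in(0,\frac13]$. Then the indices can be split into two groups, each with total weight $\sum|v_j|^2$ at least $\kappa$. To see this, use a single index of weight at least $1/3$ as one group if there is such an index; otherwise add indices until the weight first reaches $1/3$.

Along a further subsequence, the two partial sums converge in law to independent random variables. By the fourth moment bound, both limits have variance at least $\kappa$. Their sum is supported on $\theta_a([q])$. Choose $y_1\ne y_2$ in the support of the first and $z_1\ne z_2$ in the support of the second. All four sums $y_i+z_j$ lie in $\theta_a([q])$, and
$$(y_1+z_1)+(y_2+z_2)=(y_1+z_2)+(y_2+z_1).$$
Since $y_1+z_1$ equals neither term on the right, this contradicts (G1).

Hence $\max_j|v_j|^2\to1$. Along a subsequence, the largest coefficient $v_j$ converges to a unit vector $v$, and the rest of the sum tends to zero in mean square. The function $\langle v,\theta(\cdot)\rangle$ must take all its values in $\theta_a([q])$, so it equals $\theta_a\circ\pi$ for some $\pi:[q]\to[q]$. By (G2), $\pi$ is the identity. Thus $\E(\Xi-\theta_a(u_j))^2\to0$, a contradiction.

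\section{Conclusion}\label{S:concl}
The capacity of Cover's symmetric relay channel cannot be computed, or approximated to within a constant, although its values at $R_0=0$ and $R_0=\infty$ and its critical link rate all have single-letter descriptions. The difficulty requires neither an asymmetry between the receivers nor zeros in the transition matrix. It arises because the source can make the relay's observations cheaper to describe by correlating its inputs across time, and the best pattern of correlation can encode an undecidable problem.

The theorem concerns the class of all symmetric channels, and the alphabets in the reduction are not bounded. It does not exhibit a single symmetric channel whose capacity is an uncomputable number. It also leaves open whether the binary symmetric and Gaussian cases have computable capacities. Lemma~\ref{L:logdet} holds for arbitrary codes in Gaussian noise and may be useful for the latter.

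\appendices

\section{Proof of Lemma~\ref{L:generic}}\label{A:generic}
Let $\mathcal H$ be the $(q-1)$-dimensional space of mean-zero functions on $[q]$, and take a uniformly random orthonormal $d$-tuple in $\mathcal H$. Each $\theta_a$ is uniform on the unit sphere of $\mathcal H$. A nontrivial equation in (G1) defines a proper subspace of $\mathcal H$, so (G1) holds almost surely.

Fix a map $\pi$ other than the identity. Suppose that $\theta_a\circ\pi$ is a multiple of $\theta_a$ with positive probability. Linear dependence of $h\circ\pi$ and $h$ is a homogeneous polynomial condition on $h$, so it then holds for every $h\in\mathcal H$. A linear map for which every vector is an eigenvector is scalar, so $h\circ\pi=\lambda h$ on $\mathcal H$ for some $\lambda$. For each $u$, the vector $\mathbf e_{\pi(u)}-\lambda\mathbf e_u$ is then orthogonal to $\mathcal H$, and hence constant. Since $q\ge3$, it is zero. This gives $\pi(u)=u$ for all $u$, a contradiction.

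So almost surely $\theta_a\circ\pi$ either lies outside $\mathcal H$ or has a nonzero component orthogonal to $\theta_a$ in $\mathcal H$. Given $\theta_a$, the other coordinates span a uniformly random $(d-1)$-dimensional subspace of a space of dimension $q-2>d-1$. It contains that component with probability zero. Thus (G2) also holds almost surely.

The generic frames therefore form a nonempty set, which is clearly open. Since $q$ is a power of two, the nonconstant Walsh functions form a rational orthonormal basis of $\mathcal H$. Rational orthogonal matrices are dense in the orthogonal group, by the Cayley transform. So some generic frame is rational.

\section{Proof of Lemma~\ref{L:quant}}\label{A:quant}
For an integer $h\ge1$, round each coordinate of $Y_1$ to the nearest multiple of $2^{-h}$ in $[-h,h]$. Let $W_h$ be the resulting transition matrix from $[l]$. Its entries and the mean square rounding errors are computable, and the errors tend to zero as $h\to\infty$.

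For large $h$, $W_h$ has full row rank. Otherwise there would be unit vectors annihilating $W_h$ for infinitely many $h$. A limit point $\lambda$ of these would satisfy $\sum_j\lambda_j\mathcal N(\mu_j,I)=0$. Taking Fourier transforms shows that this is impossible for distinct $\mu_j$.

Search for an $h$ for which full rank, and mean square errors below $\vartheta^2/2$, can both be verified. Let $\Omega$ be the corresponding grid and let $W_h^+=W_h^{\mathsf T}(W_hW_h^{\mathsf T})^{-1}$. For a rational $\tau\in(0,1)$, put $T_0=(1-\tau)I+\tau U$, where $U$ is the stochastic matrix on $\Omega$ with equal entries. For a rational stochastic matrix $W'$, put
$$T=T_0+W_h^+(W'-W_hT_0).$$
Then $W_hT=W'$ and the rows of $T$ sum to one. If $\tau$ is small and $W'$ is sufficiently close to $W_hT_0$, then $T$ has positive entries, and rounding followed by $T$ has mean square error below $\vartheta^2$. These are strict inequalities between computable numbers, so a search finds such $\tau$ and $W'$. The entries of $W'=W_hT$ are positive, and rounding followed by $T$ is the required random map.

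\end{document}
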